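\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title[Four-dimensional polyhedra of large diameter]{Four-Dimensional Polyhedra Exceed the Hirsch Bound by a Factor of $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We construct unbounded $4$-dimensional polyhedra with $n$ facets
  whose edge graphs have diameter at least $\frac32n-O(\sqrt n)$. The
  previous lower bound, $n-3$, was obtained by Klee and Walkup in
  1967, and the upper bound is $2n$. So Hirsch's original conjecture
  fails by a constant factor in the first dimension in which it fails
  at all. The same holds for the monotone Hirsch conjecture: there are
  bounded linear programs with four variables and $n$ constraints on
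  which, from a suitable starting vertex, the simplex method needs
  $\frac32n-O(\sqrt n)$ pivots under every pivot rule.
\end{abstract}
\maketitle

In 1957 Hirsch conjectured that any two vertices of a $d$-dimensional
polyhedron with $n$ facets are joined by a path of at most $n-d$
edges. His question has split into three. We write $\Delta_u(d,n)$ for
the largest diameter of a pointed $d$-polyhedron with at most $n$
facets, and $\Delta(d,n)$ for the same maximum over polytopes. The
\emph{monotone} diameter $\Delta_m(d,n)$ is the largest number of edges
needed, in such a polytope, to get from a given vertex to the unique
optimum of a linear function without ever making the function worse.

The Hirsch bound holds for all three functions when $d\leq3$. For
polytopes, Bremner and Schewe~\cite{BS} proved it for $n-d\leq6$.
Santos~\cite{Santos} disproved it in dimension $43$, and showed that it
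fails by a constant factor in some fixed large dimension. The dimension
of a counterexample has since been lowered to $20$~\cite{MSW} and to
$19$~\cite{Swirszcz}, and OpenAI has announced polytopes of
superpolynomial diameter (see~\cite{CW}). These results give no
information about small dimensions. There, as far as we know, the
following bounds have not been improved, apart from the additive
constant in the upper bound. See the surveys~\cite{KK,KS} for
background.

\begin{lemma}[Klee~\cite{Klee}, Klee and Walkup~\cite{KW},
  Todd~\cite{Todd}, Larman~\cite{Larman}]
  \label{lem:known}
  For $n>d\geq3$:
  \begin{enumerate}
  \item $\Delta_u(3,n)\leq n-3$ and $\Delta_m(3,n)\leq n-3$;
  \item both $\Delta_u(d,n)$ and $\Delta_m(d,n)$ are at least
    $n-d+\min\{\lfloor\frac d4\rfloor,\lfloor\frac{n-d}4\rfloor\}$;
  \item $\Delta_u(d,n)\leq2^{d-3}n$.
  \end{enumerate}
\end{lemma}

In dimension four, then, the known counterexamples exceed the Hirsch
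bound by a single step, while the upper bound is about twice the Hirsch
bound. We close half of this gap.

\begin{theorem}\label{thm:main}
  For every odd $N\geq3$ and every $g\geq2$ there is a simple
  $4$-polyhedron with $2g(N+1)+8$ facets and diameter at least
  $(g-2)(3N-2)$. Consequently, for every fixed $d\geq4$,
  \[
    \Delta_u(d,n)\geq\tfrac32n-O(\sqrt n).
  \]
\end{theorem}

\begin{theorem}\label{thm:monotone}
  For every fixed $d\geq4$ we have
  $\Delta_m(d,n)\geq\frac32n-O(\sqrt n)$.
\end{theorem}

By Lemma~\ref{lem:known}, dimension four is the least possible in both
theorems. Theorem~\ref{thm:monotone} concerns bounded polytopes, but we
do not decide whether $\Delta(4,n)\leq n-4$.

In Section~\ref{sec:chains} we glue copies of the Klee--Walkup
polyhedron into a chain, which already gives the factor $5/4$. In
Section~\ref{sec:splitting} we replace certain ridges of the chain by
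many new facets and list the vertices of the result.
Section~\ref{sec:shortcuts} shows that this polyhedron has no short path
from one end to the other, and Section~\ref{sec:monotone} treats
monotone paths. No step needs a computer.

\section{Chains of Klee--Walkup polyhedra}
\label{sec:chains}

We identify a facet with its \emph{slack function}, an affine function
that vanishes on the facet and is nonnegative on the polyhedron. We
identify a vertex of a simple $4$-polyhedron with the set of its four
facets. Two vertices are then adjacent if and only if they share three
facets. Since the edge graph is connected, a nonempty list of vertices
is complete as soon as every edge at a listed vertex is unbounded or
leads to another listed vertex.

\begin{definition}
  An unbounded simple pointed $4$-polyhedron is \emph{tame} if, along
  each unbounded edge, every slack function tends to infinity, except
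  for the three that vanish on that edge.
\end{definition}

Equivalently, the projective closure of the polyhedron is a simple
polytope. The closure has one more facet, the facet at infinity.

We start from the example of Klee and Walkup, with coordinates adapted
from Kim and Santos~\cite{KS}.

\begin{lemma}[Klee and Walkup~\cite{KW}]\label{lem:KW}
  There is a tame polyhedron $K$ with eight facets $a,b,a',b'$ and
  $A,B,A',B'$ whose vertices are:
  \begin{enumerate}
  \item the nine unions of an edge of the path $(b,a,a',b')$ with an
    edge of the path $(A,B,B',A')$;
  \item the two \emph{caps} $\{a,b,a',b'\}$ and $\{A,B,A',B'\}$;
  \item the four \emph{ears} $\{b,a,a',A\}$, $\{b',a',a,A'\}$,
    $\{A,B,B',b'\}$ and $\{A',B',B,b\}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Take the inequalities $\langle v,y\rangle\leq1$ for the following
  vectors $v$:
  \begin{align*}
    b&:(-3,3,1,4), & a&:(-2,1,1,5),\\
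    A&:(3,3,-1,4), & B&:(1,2,-1,5),\\
    b'&:(3,-3,1,4), & a'&:(2,-1,1,5),\\
    A'&:(-3,-3,-1,4), & B'&:(-1,-2,-1,5).
  \end{align*}
  The map $y\mapsto(y_2,-y_1,-y_3,y_4)$ permutes each column cyclically.
  Up to this symmetry, the fifteen vertices are
  \[
    \tfrac1{29}(1,3,3,5),\quad \tfrac1{45}(2,4,5,8),\quad
    \tfrac15(0,0,0,1),\quad (0,0,1,0),\quad \tfrac1{18}(1,2,3,3).
  \]
  Twelve triples of facets lie in only one of these vertices. They form
  the orbits of $\{b,a,b'\}$, $\{b,a',A\}$ and $\{a',b',A\}$. The
  corresponding edges have directions $(-1,-1,4,-1)$, $(19,20,57,-15)$
  and $(8,7,21,-6)$, and in each case the other five slack functions
  increase strictly.
\end{proof}

Polytopes of large diameter are often assembled by connected sums
\cite{HK,Santos}, which destroy the two vertices at which the pieces are
joined. For $K$ we can do better. Two of the four edges at each cap are
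unbounded, so we can join two copies at a cap and keep that vertex.

\begin{lemma}\label{lem:chain}
  For every $m\geq1$ there is a tame polyhedron $K_m$ with the following
  properties. Its facets form \emph{layers} $\{a_k,b_k,a_k',b_k'\}$ for
  $0\leq k\leq m$. Its vertices are obtained from the list in
  Lemma~\ref{lem:KW} by substituting, for $k=1,\dots,m$, layer $k-1$ for
  $a,b,a',b'$ and layer $k$ for $A,B,A',B'$.
\end{lemma}
\begin{proof}
  Let $K_1=K$. For $m>1$, let $P=K_{m-1}$ and let $Q$ be a new copy of
  $K$. Use the slack functions $\alpha=(a,a')$ and $\beta=(b,b')$ of the
  last layer of $P$ as coordinates for $P$, and those of the first layer
  of $Q$ as coordinates for $Q$. Both polyhedra then lie in the
  nonnegative orthant and have a cap at the origin.

  By Lemma~\ref{lem:KW}, the two $\beta$-axes are unbounded edges of
  $P$, and the two $\alpha$-axes are unbounded edges of $Q$. Write the
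  remaining slack functions of $P$ and of $Q$, respectively, as
  \[
    1+\langle\lambda,\alpha\rangle+\langle\mu,\beta\rangle
    \qquad\text{and}\qquad
    1+\langle\lambda',\alpha\rangle+\langle\mu',\beta\rangle .
  \]
  By tameness, all the vectors $\mu$ and $\lambda'$ are strictly
  positive. For $\eta>0$ put
  \[
    P_\eta=\{(\alpha,\eta\beta):(\alpha,\beta)\in P\},\qquad
    Q_\eta=\{(\eta\alpha,\beta):(\alpha,\beta)\in Q\}.
  \]
  At the image of a point $(\alpha,\beta)$ of $P$, a remaining slack
  function of $Q_\eta$ takes the value
  \[
    1+\eta^{-1}\langle\lambda',\alpha\rangle
     +\eta\langle\mu',\beta\rangle .
  \]
  For small $\eta$ this is positive at every vertex of $P$. It also
  tends to infinity along every unbounded edge of $P$ other than the
  $\beta$-axes. Indeed, the face $\alpha=0$ of $P$ is a quadrant, so any
  other unbounded edge leaves this face, and by tameness its direction
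  has a nonzero $\alpha$-component. The same holds with $P$ and $Q$
  exchanged.

  Hence all vertices and edges of $P_\eta$ and $Q_\eta$ survive in
  $P_\eta\cap Q_\eta$, except that each of the four axes is cut down to
  the bounded edge that the other polyhedron has on it. The list of
  vertices is therefore complete, and $K_m=P_\eta\cap Q_\eta$ is tame.
\end{proof}

This already removes the term $\lfloor d/4\rfloor$ from the bound of
Klee and Walkup.

\begin{proposition}\label{prop:54}
  For all $n\geq d\geq4$ we have
  $\Delta_u(d,n)\geq n-d+\lfloor\frac{n-d}4\rfloor$.
\end{proposition}
\begin{proof}
  In $K$, each cap is adjacent only to the two ears with which it shares
  three facets. An ear of one cap and an ear of the other are not
  adjacent and have no common neighbour. So the caps are at distance at
  least $5$.

  The polyhedron $K_m$ has $4m+4$ facets, and its inner caps are cut
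  vertices of its graph. Its outer caps are therefore at distance at
  least $5m$. For $m=0$, use the orthant. Truncating the point at
  infinity of an unbounded edge at the last vertex adds one facet and
  one step, and this can be repeated. This proves the case $d=4$. Taking
  the product with a half-line raises $d$ and $n$ by one and does not
  change the graph.
\end{proof}

\section{Splitting ridges}
\label{sec:splitting}

Our second operation cuts off all vertices of a ridge but one. It is
polar to a simple case of Shemer's sewing construction~\cite{Shemer};
compare also Barnette's facet splitting~\cite{Barnette}.

\begin{lemma}\label{lem:cut}
  Let $v=\{l,r,p,q\}$ be a vertex of a tame polyhedron. Then there is a
  tame polyhedron with one further facet $x$, whose vertices are
  obtained as follows. Replace each vertex $\{l,r\}\cup e$ other than
  $v$ by $\{l,x\}\cup e$ and $\{x,r\}\cup e$, and add $\{l,r,x,p\}$ and
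  $\{l,r,x,q\}$.
\end{lemma}
\begin{proof}
  Work in the projective closure, which is a simple polytope. For small
  $\gamma>0$, the function $p+q-\gamma$ is negative at $v$ and positive
  at all other vertices of the polygon $l\cap r$. For small
  $\varepsilon>0$, the function $x=l+r-\varepsilon(p+q-\gamma)$ is then
  negative at those other vertices and positive at all remaining
  vertices of the polytope. Adding the inequality $x\geq0$ gives a
  simple polytope. Its new vertices lie on the edges that have exactly
  one end cut off.
\end{proof}

We apply this repeatedly, alternating between two places on the ridge.
From now on $N=2h+1\geq3$ is odd. For facets $x_{-1},\dots,x_{N+1}$ we
abbreviate $[i]=\{x_i,x_{i+1}\}$.

\begin{lemma}\label{lem:block}
  Let $\{x_0,x_N,x_{-1},u\}$ and $\{x_0,x_N,x_{N+1},w\}$ be vertices of a
  tame polyhedron, where the six facets named are distinct. Let $E$ be
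  the set of pairs $e$ such that $\{x_0,x_N\}\cup e$ is one of the other
  vertices on the ridge $x_0\cap x_N$. Then there is a tame polyhedron
  with further facets $x_1,\dots,x_{N-1}$ in which the vertices on this
  ridge are replaced by the following, and all other vertices are
  unchanged:
  \begin{enumerate}[(a)]
  \item $[i]\cup e$, for $0\leq i\leq N-1$ and $e\in E$;
  \item $[i]\cup[j]$, for $-1\leq i\leq j-2$ and $i+j\leq N-2$;
  \item $[i]\cup\{x_{N-1-i},u\}$, for $-1\leq i\leq N-1$ and $i\neq h$;
  \item $[i]\cup[j]$, for $i+2\leq j\leq N$ and $i+j\geq N+1$;
  \item $[i]\cup\{x_{N+1-i},w\}$, for $0\leq i\leq N$ and $i\neq h+1$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We pass through the stages
  \[
    (i,j)=(0,N),\ (1,N),\ (1,N-1),\ (2,N-1),\ \dots,\ (h,h+1).
  \]
  At stage $(i,j)$ the facets $x_0,\dots,x_i$ and $x_j,\dots,x_N$ exist,
  and the vertices on $x_i\cap x_j$ are the sets $\{x_i,x_j\}\cup e$ with
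  $e$ in
  \begin{multline*}
    E(i,j)=E\cup\bigl\{\{u,x_{i-1}\},\{x_{j+1},w\}\bigr\}\\
    \cup\bigl\{[p]:-1\leq p\leq i-2\text{ or }j+1\leq p\leq N\bigr\}.
  \end{multline*}
  This holds at the start.

  If $i+j=N$ and $i<h$, apply Lemma~\ref{lem:cut} to the ridge
  $x_i\cap x_j$. Keep the vertex with $e=\{u,x_{i-1}\}$ and call the new
  facet $x_{i+1}$. The vertices on $x_{i+1}\cap x_j$ are then given by
  $E(i+1,j)$. The other resulting vertices are $[i-1]\cup\{x_j,u\}$ and
  the sets $[i]\cup e$ with $e\in E(i,j)$, $e\neq\{u,x_{i-1}\}$. They are
  never changed again.

  If $i+j=N+1$, keep instead the vertex with $e=\{x_{j+1},w\}$ and call
  the new facet $x_{j-1}$. The vertices on $x_i\cap x_{j-1}$ are given by
  $E(i,j-1)$. The other resulting vertices are $[j]\cup\{x_i,w\}$ and the
  sets $[j-1]\cup e$ with $e\in E(i,j)$, $e\neq\{x_{j+1},w\}$.

  At the last stage we are left with the vertices $[h]\cup e$ for
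  $e\in E(h,h+1)$.

  We now collect the vertices. For $0\leq i\leq h$, stage $(i,N-i)$ joins
  $[i]$ to the members of $E$, to $[p]$ for $p\leq i-2$, to $[p]$ for
  $p\geq N+1-i$, and to $\{x_{N+1-i},w\}$. For $h<j\leq N-1$, stage
  $(N-j,j+1)$ joins $[j]$ to the members of $E$, to $[p]$ for
  $p\leq N-2-j$, to $[p]$ for $p\geq j+2$, and to $\{x_{N-1-j},u\}$. This
  gives all of (a), (b) and (d), as well as (c) for $i>h$ and (e) for
  $i\leq h$. The kept vertices, together with
  $[h]\cup\{u,x_{h-1}\}$, are the rest of (c) and (e).
\end{proof}

The vertices in (b) and (d) follow Gale's evenness pattern for cyclic
polytopes. What matters here is that this pattern has been separated
into two parts, one attached to $u$ and one to $w$.

We now define the polyhedron $P(g,N)$ of Theorem~\ref{thm:main}. Start
with $K_{g+1}$. For each layer $k$ with $1\leq k\leq g$, apply
Lemma~\ref{lem:block} with
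\[
  x_0=a_k,\quad x_N=b_k,\quad x_{-1}=b_k',\quad x_{N+1}=a_k',\quad
  u=b_{k-1}',\quad w=a_{k+1}.
\]
The two vertices required by the lemma are the two ears on
$a_k\cap b_k$. Apply the lemma once more with primed and unprimed letters
exchanged. The new facets are counted as part of layer $k$. This layer
thus consists of two \emph{halves}, $x_0,\dots,x_N$ and
$x_0',\dots,x_N'$, and $x_{-1}=x_N'$, $x_{N+1}=x_0'$.

These $2g$ operations do not interfere with one another. Each ear lies
on at most one of the ridges being split, and a vertex of type (b)--(e)
lies on none of the other ridges being split. So $P(g,N)$ is tame and has
$2g(N+1)+8$ facets.

Every vertex has its facets in one layer or in two consecutive layers.
Call a vertex \emph{inner} if at least three of its facets lie in one
layer $k$ with $1\leq k\leq g$. The inner vertices of layer $k$ are:
\begin{itemize}
\item the \emph{square} vertices $[i]\cup[i']'$ with
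  $0\leq i,i'\leq N-1$, where $[i']'=\{x'_{i'},x'_{i'+1}\}$;
\item for each half, the \emph{entry} vertices, of types (b) and (c);
\item for each half, the \emph{exit} vertices, of types (d) and (e).
\end{itemize}
For $1\leq k<g$, the vertices with two facets in layer $k$ and two in
layer $k+1$ form the $k$th \emph{grid}. They are the unions of an edge of
the first and an edge of the second of the following paths:
\begin{equation}\label{eq:paths}
  \begin{aligned}
    &(x_N,\dots,x_0,x_0',\dots,x_N') &&\text{in layer }k,\\
    &(x_0,\dots,x_N,x_N',\dots,x_0') &&\text{in layer }k+1.
  \end{aligned}
\end{equation}
Any vertex that is neither inner nor in one of these grids contains a
facet of layer $0$ or of layer $g+1$.

\section{Shortcuts}
\label{sec:shortcuts}

To exclude short paths we give each inner vertex a level, and show that a
path gains at most one level per step. Put $T=3N-2$. For an entry or exit
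vertex $V$, let $\max V$ and $\min V$ be the largest and smallest index
of a facet of $V$ in its layer. Indices are taken in the numbering
$-1,\dots,N+1$ of the half to which $V$ belongs. The \emph{level} of an
inner vertex $V$ of layer $k$ is
\[
  \varphi(V)=kT+
  \begin{cases}
    N-\max V   &\text{if $V$ is an entry vertex,}\\
    2N-2-i-i'  &\text{if $V=[i]\cup[i']'$,}\\
    2N-2-\min V&\text{if $V$ is an exit vertex.}
  \end{cases}
\]

\begin{lemma}\label{lem:inner}
  Adjacent inner vertices belong to the same layer, and their levels
  differ by at most $1$. No entry vertex is adjacent to an exit vertex.
\end{lemma}
\begin{proof}
  Inner vertices of different layers share at most two facets. So do
  entry or exit vertices of different halves of one layer, because each
  has at most one facet from the other half and the two halves use
  different facets $u$ and $w$. The claim is clear for two square
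  vertices. By symmetry, it remains to consider the unprimed half.

  \emph{An entry and an exit vertex.} Consider a triple of facets of an
  entry vertex that does not contain $u$. Its smallest and largest
  indices add up to at most $N$. For a triple of facets of an exit vertex
  that does not contain $w$, they add up to at least $N+1$. So there is
  no common triple.

  \emph{Two entry vertices.} The two largest indices in a vertex $V$ of
  type (b) are consecutive. Hence the largest index in any triple of $V$
  is $\max V$ or $\max V-1$. This settles the cases in which one of the
  two vertices has type (b). The vertices of type (c) have the index sets
  \[
    \{-1,0,N\},\ \{0,N-1,N\},\ \{0,1,N-1\},\ \{1,N-2,N-1\},\ \dots,\
    \{h-1,h,h+1\}.
  \]
  Only neighbours in this list are adjacent, and their maxima differ by
  at most $1$.

  \emph{Two exit vertices.} The same argument applies to the smallest
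  indices. The vertices of type (e) have the index sets
  \[
    \{0,1,N+1\},\ \{1,N,N+1\},\ \{1,2,N\},\ \{2,N-1,N\},\ \dots,\
    \{h,h+1,h+2\}.
  \]

  \emph{An entry and a square vertex.} The common triple must be
  $[j]\cup\{x_N'\}$ for some $0\leq j\leq N-1$. The square vertex is then
  $[j]\cup[N-1]'$, of level $kT+N-1-j$. The entry vertex is
  $[-1]\cup[j]$ if $j\geq1$, and $[-1]\cup[1]$ if $j=0$. Its level is the
  same or one less.

  \emph{An exit and a square vertex.} The common triple must be
  $[i]\cup\{x_0'\}$ for some $0\leq i\leq N-1$. The square vertex is then
  $[i]\cup[0]'$, of level $kT+2N-2-i$. The exit vertex is
  $[0]\cup\{x_{N+1},w\}$ if $i=0$, it is $[i]\cup[N]$ if
  $1\leq i\leq N-2$, and it is $[N-2]\cup[N]$ if $i=N-1$. Its level is
  the same or one more.
\end{proof}

\begin{lemma}\label{lem:grid}
  Let $U$ and $V$ be inner vertices joined by a path of length $L\geq2$
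  whose other vertices all lie in the $k$th grid. Then
  $|\varphi(U)-\varphi(V)|\leq L$.
\end{lemma}
\begin{proof}
  Number the edges of each path in~\eqref{eq:paths} from $-N$ to $N$.
  Grid vertices then become points $(\xi,\eta)$ of $\{-N,\dots,N\}^2$,
  and a step inside the grid changes one coordinate by one. Exchanging
  primed and unprimed letters negates both coordinates.

  The only inner vertices adjacent to the grid are those of type (e) in
  layer $k$ and those of type (c) in layer $k+1$. We determine where they
  are attached, first for the unprimed halves.

  A vertex of type (e) contains $w=a_{k+1}$, which is the first facet of
  the second path in~\eqref{eq:paths}. It shares with its grid neighbour
  either the edge $\{x_0,x_0'\}$ of the first path, or an edge $[s-1]$
  with $1\leq s\leq N$. Put $s=0$ in the former case. The neighbour is
  then $(-s,-N)$. By the list in the previous proof, the vertex has level
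  $kT+2N-2-\mu(s)$, where
  \[
    \mu(0)=0,\qquad \mu(s)=\min\{s-1,\ h,\ N+2-s\}\quad(1\leq s\leq N).
  \]

  A vertex of type (c) contains $u=b_k'$, which is the last facet of the
  first path. It shares with its grid neighbour either the edge
  $\{x_N,x_N'\}$ of the second path, or an edge $[N-t]$ with
  $1\leq t\leq N$. Put $t=0$ in the former case. The neighbour is then
  $(N,-t)$, and the vertex has level $(k+1)T+\nu(t)$, where
  \[
    \nu(0)=0,\qquad \nu(t)=\min\{t-1,\ N+1-t\}\quad(1\leq t\leq N).
  \]

  For the primed halves, the neighbours are $(s,N)$ and $(-N,t)$, with
  the same levels.

  The path spends $L-2$ steps inside the grid. Suppose first that $U$ and
  $V$ belong to the same layer. If they belong to the same half, the
  claim holds because $\mu$ and $\nu$ are $1$-Lipschitz. If they belong
  to different halves, then $L-2\geq2N$, which exceeds every value of
  $\mu$ and $\nu$.

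  Otherwise we may assume that $U$ is attached at $(-s,-N)$ and that $V$
  lies in layer $k+1$. Then
  \[
    \varphi(V)-\varphi(U)=N+\mu(s)+\nu(t)>0.
  \]
  If $V$ is attached at $(N,-t)$, then $L\geq2+(N+s)+(N-t)$, and we use
  $\mu(s)\leq s$ and $\nu(t)\leq N+1-t$. If $V$ is attached at $(-N,t)$,
  then $L\geq2+(N-s)+(N+t)$, and we use $\mu(s)\leq N+2-s$ and
  $\nu(t)\leq t$. In both cases $\varphi(V)-\varphi(U)\leq L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We first show that the square vertices of layer $k$ separate the graph
  of $P(g,N)$, for $1\leq k\leq g$. Say that a vertex is \emph{before}
  $k$ if it contains a facet of an earlier layer or is an entry vertex of
  layer $k$. Say that it is \emph{after} $k$ if it contains a facet of a
  later layer or is an exit vertex of layer $k$. Every vertex other than
  the square vertices of layer $k$ is of exactly one of these two kinds.
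  If two vertices of different kinds shared three facets, these facets
  would lie in layer $k$. The two vertices would then be an entry and an
  exit vertex, contrary to Lemma~\ref{lem:inner}.

  Now take any path from a square vertex of layer $1$ to a square vertex
  of layer $g$. Consider the part between its last visit to a square
  vertex of layer $1$ and its next visit to a square vertex of layer $g$.
  The intermediate vertices of this part are after $1$ and before $g$.
  So it consists of inner vertices and of vertices of the grids
  $1,\dots,g-1$. Different grids are not adjacent. By
  Lemmas~\ref{lem:inner} and~\ref{lem:grid}, the length of this part is
  at least the difference between the levels of its ends, which is at
  least
  \[
    gT-(T+2N-2)\geq(g-2)(3N-2).
  \]

  Given $n$, choose an odd $N=\sqrt n+O(1)$ and put
  $g=\lfloor(n-8)/(2N+2)\rfloor$. Then $P(g,N)$ has at most $n$ facets,
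  and
  \[
    (g-2)(3N-2)=\tfrac32n-O(n/N+N)=\tfrac32n-O(\sqrt n).
  \]
  For $d>4$, take the product with an orthant of dimension $d-4$.
\end{proof}

\section{The monotone case}
\label{sec:monotone}

We pass from polyhedra to monotone paths on polytopes by the projective
transformation used by Todd~\cite{Todd}.

\begin{proposition}\label{prop:monotone}
  If a tame polyhedron $P$ with $n$ facets has two vertices $U$ and $V$
  at distance $L$, then $\Delta_m(4,n+1)\geq L$.
\end{proposition}
\begin{proof}
  Move $V$ to the origin, and let $\ell$ be the sum of its four slack
  functions. This linear function is positive on $P\setminus\{V\}$ and on
  every nonzero recession direction of $P$. The map
  $y\mapsto y/(1+\ell(y))$ therefore takes $P$ onto a polytope $\bar P$
  with $n+1$ facets, minus the facet on which $\ell=1$.

  The origin is the unique minimizer of $\ell$ on $\bar P$, and $\ell<1$
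  at the image of $U$. A path from there along which $\ell$ never
  increases cannot meet the new facet. So it is the image of a path in
  $P$, and it needs at least $L$ edges to reach the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
  For $d=4$, apply Proposition~\ref{prop:monotone} to $P(g,N)$. For
  $d>4$, take the product of $\bar P$ with a simplex of dimension $d-4$.
  Add to $\ell$ a linear function that has a unique minimizer on the
  simplex, and start over that minimizer. A monotone path then stays in
  this copy of $\bar P$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Table~\ref{tab:new} summarizes what is now known about $\Delta_u$ and
$\Delta_m$ in dimension four. The bounds valid for all $n$ come from
Propositions~\ref{prop:54} and~\ref{prop:monotone}.

\begin{table}[ht]
  \centering
  \caption{Lower bounds in dimension four, for $n\geq8$. The last two
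    columns are proved in this article.}
  \label{tab:new}
  \begin{tabular}{lccc}
    \toprule
    & known before & all $n$ & large $n$\\
    \midrule
    $\Delta_u(4,n)$ & $n-3$ & $n-4+\lfloor\frac{n-4}4\rfloor$
      & $\frac32n-O(\sqrt n)$\\
    \addlinespace
    $\Delta_m(4,n)$ & $n-3$ & $n-5+\lfloor\frac{n-5}4\rfloor$
      & $\frac32n-O(\sqrt n)$\\
    \bottomrule
  \end{tabular}
\end{table}

Two questions remain. First, the ratio $\Delta_u(4,n)/n$ lies
asymptotically between $3/2$ and $2$, and we do not know its limiting
value. Second, the Hirsch conjecture for bounded $4$-polytopes is still
open. Our examples do not disprove it, because paths in the closure of
$P(g,N)$ can run along the facet at infinity and avoid the squares and
grids. They do show that a proof of it would have to use boundedness in
an essential way, even to reach a bound of $cn$ with $c<3/2$ by a method
that would otherwise apply to all polyhedra, and that it could not rely
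on monotone paths for an arbitrary objective function.

\end{document}
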